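\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\IC}{\mathbb C}
\newcommand{\IN}{\mathbb N}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
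\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\title[The dynamical exponent of reflection positive chains]{Quantum Dirichlet Forms and the Dynamical Exponent of Reflection Positive Spin Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At a quantum critical point, time scales like the $z$-th power of length. In this article we prove that $z=1$ for all irreducible reflection positive quantum spin chains with nearest-neighbor interaction: in every periodic ground state, the equal-time and the imaginary-time correlations of a local observable decay in the same way, up to a logarithmic change of scale. We also prove that in every pure periodic ground state the entanglement entropy of an interval is at most polylogarithmic in its length. Neither a spectral gap nor integrability is assumed. The proofs rest on the fact that the Hamiltonian defines a quantum Dirichlet form over the half-chain algebra, which allows the modular group to take the place of the missing Lorentz boosts.
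\end{abstract}

\maketitle

\section{Introduction}

Quantum Dirichlet forms are the quadratic forms of KMS-symmetric quantum Markov semigroups \cite{GL95,Cip97}. Their differential structure was found by Cipriani and Sauvageot in the tracial case \cite{CS03} and by Vernooij and Wirth for general states \cite{VW23,VW26}. One outcome of \cite{VW26} is that every quantum Dirichlet form $\cE$ satisfies
\begin{equation}\label{eq:boost}
\cE(\Delta^{it}\xi)\leq e^{2\pi\abs t}\cE(\xi),
\end{equation}
where $\Delta$ is the modular operator of the reference state. In relativistic quantum field theory, the modular group of a wedge acts by Lorentz boosts, and $e^{2\pi\abs t}$ is exactly the factor by which these can raise the energy. This suggests that Dirichlet forms retain a part of relativistic kinematics even when there is no Lorentz symmetry. We will make this precise for quantum spin chains.

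The standard critical spin chains are believed to be described at large scales by conformal field theory. Two basic predictions of this picture are that space and imaginary time scale in the same way, that is, the dynamical exponent is $z=1$, and that the entanglement entropy of an interval grows logarithmically \cite{CC04}.

Neither prediction follows from locality. Lieb--Robinson bounds give the inequality $z\geq1$, which underlies the exponential clustering theorem \cite{HK06,NS06}, but this theorem has no converse in general. Large classes of frustration-free chains have $z\geq 2$ \cite{MSW24}, and there are translation-invariant chains whose entanglement grows like a power of the length \cite{Ira10,MS16}. The general upper bounds on entanglement assume a spectral gap \cite{Has07} or take the low-temperature thermodynamics as an input \cite{BC15,GA26}. Free and Bethe-solvable chains can be analyzed in much more detail, but we are not aware of a structural condition on the interaction that was known to imply $z\leq 1$.

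In this article we show that reflection positivity \cite{DLS78,FILS78}, together with an algebraic irreducibility condition, suffices. This covers the antiferromagnetic Heisenberg and XYZ chains of any spin, $SU(N)$ antiferromagnets, a part of the bilinear-biquadratic family and the ferromagnetic Potts, clock, Ashkin--Teller and Blume--Capel chains. Reflection positivity is also behind the recent proof of the Haldane gap and its extensions \cite{Ope26,Lu26}. Those arguments certify a gap from a finite computation, while ours are aimed at the critical case.

Let $\Omega$ be a periodic ground state of such a chain and $H$ its Hamiltonian. For a local observable $A$ let $G_A(t)=\ip{A\Omega,e^{-tH}A\Omega}$, and let $F_A(j)$ be the equal-time correlation of $A$ with its mirror images at distance about $2j$. We prove that
\begin{equation*}
G_A(Cn^\kappa j)\leq F_A(j)+Ce^{-n},\qquad F_A(j)\leq C\,G_A\Big(\frac j{Cn}\Big)+Ce^{-n}
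\end{equation*}
for all $n\geq1+\log j$ (Theorem \ref{thm:z}). The second inequality is a standard consequence of Lieb--Robinson bounds, and the first one is new. In particular, $F_A$ and $G_A$ always have the same decay exponents. Moreover, if the ground state is pure, we prove that every interval of length $\ell\geq 2$ has entropy
\begin{equation*}
S\leq C(\log\ell)^\kappa
\end{equation*}
(Theorem \ref{thm:entropy}). The exponent $\kappa$ depends on the interaction. We do not remove the logarithmic losses. Thus we obtain neither the conjectured bound $C\log\ell$ nor a spectral gap from exponential clustering.

Both results come from a comparison of two operators on the standard Hilbert space of the half-chain algebra. The first is $H$, which turns out to generate a quantum Dirichlet form $\cE$. The second is the transfer operator $T$, which governs equal-time correlations. We show that $T$ is the average of the lattice translation over the modular group with weight $2/\cosh2\pi t$. Hence a vector on which $1-T$ has size $m$ is carried by the modular group to momenta of order one, with an averaged probability of order $m$. Since the weight and the growth in \eqref{eq:boost} cancel exactly, it is then enough to know that momenta of order one cost energy. This in turn follows from the fact that in states of low energy, a single site can be recovered from the sites to its right. The outcome is the inequality $1-T\lesssim H$ up to logarithms (Theorem \ref{thm:comparison}).

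Several ideas are borrowed from relativistic theories. The analytic family of translations in Section \ref{sec:transfer} is modeled on Borchers' theorem \cite{Bor92}, and \eqref{eq:boost} has the form of the modular chaos bound \cite{dBL20}. Proposition \ref{prop:QEI} is a lattice analog of the energy inequality in \cite{FH05}, and the estimate of entropy increments by energy goes back to \cite{Wal17,CF20}. For integrable chains, the role of lattice boosts is familiar from corner transfer matrices \cite{Tha86}.

The article is organized as follows. Section \ref{sec:prelim} contains the setting and the known results we use. In Section \ref{sec:local} we study states of low energy on finite intervals. In Section \ref{sec:Dirichlet} we identify the Hamiltonian as a quantum Dirichlet form, and in Section \ref{sec:transfer} we compare it with the transfer operator. The dynamical exponent is treated in Section \ref{sec:z} and the entanglement entropy in Section \ref{sec:entropy}.

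\section{Preliminaries}\label{sec:prelim}

In this section we fix the notation and recall standard facts. Inner products are linear in the second argument.

\subsection{Reflection positive spin chains}

Fix self-adjoint matrices $k,v_1,\dots,v_q\in M_d(\IC)$. Let $\fA=\bigotimes_{x\in\IZ}M_d(\IC)$, and let $\fA_{>x}$ and $\fA_{\leq x}$ be the half-chain subalgebras. For $b\in M_d(\IC)$ we write $b^{(x)}$ for the copy at site $x$ of $b$ if $x$ is odd, and of the complex conjugate $\bar b$ if $x$ is even. We consider the interaction
\begin{equation*}
h_x=k^{(x)}+k^{(x+1)}-V_x,\qquad V_x=\sum_{i=1}^qv_i^{(x)}v_i^{(x+1)}.
\end{equation*}
This is the usual reflection positive form of a nearest-neighbor interaction.

Let $\Theta_x$ be the antilinear $\ast$-automorphism with $\Theta_x(b^{(y)})=b^{(2x+1-y)}$. Then $\tau=\Theta_1\Theta_0$ is the translation by two sites to the right. The antilinear automorphism $b^{(y)}\mapsto b^{(y+1)}$ maps $h_x$ to $h_{x+1}$, so that statements proved for one bond hold for all bonds.

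\begin{definition}
Let $K$ be the formal sum $\sum_{x\geq1}(2k^{(x)}-V_x)$. The chain is \emph{irreducible} if the unital algebra generated by the iterated commutators $\ad_K^j(v_i^{(1)})$, $j\geq0$, $1\leq i\leq q$, contains all observables of site $1$.
\end{definition}

Some condition of this kind is needed, since every state is a ground state of the zero interaction.

\begin{example}
\begin{enumerate}[(a)]
\item The chain is irreducible if the $v_i$ generate $M_d(\IC)$. A rotation of every second spin turns the spin matrices $S^i$ into $-\overline{S^i}$. Hence $\sum_iJ_iS^i_xS^i_{x+1}$ is an example for every spin if all $J_i\geq0$ and two of them are positive, with arbitrary single-ion anisotropy and staggered field. Further examples are $SU(N)$ antiferromagnets in which an irreducible representation alternates with its conjugate, and the spin-$1$ chains $J_1S_x\cdot S_{x+1}+J_2(S_x\cdot S_{x+1})^2$ with $J_2<0$ and $J_2\leq2J_1$.
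\item If the $v_i$ generate the diagonal matrices, then $[K,v_i^{(1)}]=2[k,v_i]^{(1)}$. Thus the chain is irreducible if the nonzero off-diagonal entries of $k$ form a connected graph. This covers the ferromagnetic Potts, clock, Ashkin--Teller and Blume--Capel chains in a nonzero transverse field.
\end{enumerate}
\end{example}

A \emph{periodic ground state} is a $\tau$-invariant state $\omega$ that minimizes $\omega(h_0+h_1)$ among such states. Adding a scalar to $k$, we assume that the minimum is $0$. We write $(\cH,\Omega)$ for the GNS representation of $\omega$ and suppress the representation map. There is a self-adjoint operator $H\geq0$ with $HA\Omega=\sum_x[h_x,A]\Omega$ for local $A$, and these vectors $A\Omega$ form a core for $H$ \cite[Section 6.2]{BR97}. The unitary $U\colon A\Omega\mapsto\tau(A)\Omega$ commutes with $H$.

From now on the chain is irreducible and $\omega$ is a periodic ground state. Unless stated otherwise, $C,c,\alpha,\kappa$ are positive constants that depend only on $k,v_1,\dots,v_q$ and may change from line to line.

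\subsection{Entropy inequalities}

We identify states of finite systems with density matrices, denote marginals by subscripts and omit tensor factors $1$. We write $D(\cdot\Vert\cdot)$ for the relative entropy, $S(X|R)=S(XR)-S(R)$ and $I(X:Z|R)=S(X|R)-S(X|RZ)$. Besides monotonicity of the relative entropy and Pinsker's inequality \cite{OP93}, we use the following facts.
\begin{enumerate}[(E1)]
\item $I(X:Z|R)\leq S(X|R)+S(X|L)$, with equality if the state on $LXRZ$ is pure.
\item $\abs{S(X|R)_\rho-S(X|R)_\sigma}\leq C\norm{\rho-\sigma}^{1/2}$, where $C$ depends only on $\dim X$ \cite{AF04}.
\item $Y\leq(\dim X)\Tr_XY$ for every positive operator $Y$ on $XR$.
\item $\rho_{XR}\otimes\sigma_L^{-1}\leq\rho_R\otimes\sigma_{LX}^{-1}$ for all invertible states $\rho$ on $XR$ and $\sigma$ on $LX$ \cite[Lemma 1]{LKH23}.
\end{enumerate}

\subsection{Modular theory and quantum Dirichlet forms}

Let $M$ be a von Neumann algebra in standard form with conjugation $J$ \cite{Tak03}. We write $\xi_\rho$ for the vector in the positive cone that represents $\rho\in M_\ast^+$, and we put
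\begin{equation*}
W(\rho;x)=\ip{\xi_\rho,xJxJ\xi_\rho},\qquad x\in M.
\end{equation*}
For matrices, $W(\rho;x)=\Tr(\rho^{1/2}x\rho^{1/2}x^\ast)$. If $\rho$ and $\sigma$ are faithful and $\lambda>0$, the relative modular operator satisfies
\begin{equation}\label{eq:variational}
\Big\langle x\xi_\rho,\frac{\Delta_{\sigma,\rho}}{\lambda+\Delta_{\sigma,\rho}}x\xi_\rho\Big\rangle=\inf_{y\in M}\Big(\rho((x-y)^\ast(x-y))+\frac1\lambda\sigma(yy^\ast)\Big),
\end{equation}
see \cite[Chapter 5]{OP93}. Since $W(\rho;x)=\norm{\Delta_{\rho,\rho}^{1/4}x\xi_\rho}^2$, it follows that $W(\rho;x)$ does not decrease when $\rho$ is restricted to a subalgebra containing $x$. For matrices this extends to all $\rho$ by continuity.

We also need the martingale convergence theorems \cite{Ara76,Lon78,OP93}. Let $\rho_n,\sigma_n$ be the restrictions of $\rho,\sigma$ to an increasing sequence of finite-dimensional subalgebras that generates $M$. Then $D(\rho_n\Vert\sigma_n)\to D(\rho\Vert\sigma)$. If $\rho,\sigma$ are faithful, then $W(\rho_n;x)\to W(\rho;x)$ for $x$ in one of the subalgebras, and $\sigma_n^{it}\rho_n^{-it}$ converges strongly to the Connes cocycle $(D\sigma:D\rho)_t$.

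Let $\Omega$ be a cyclic and separating unit vector in the positive cone, with modular operator $\Delta$. A closed densely defined quadratic form $\cE$ with $\cE(\Omega)=0$ is a \emph{quantum Dirichlet form} if $\cE(J\xi)=\cE(\xi)$ for all $\xi$, $\cE(\xi_+)\leq\cE(\xi)$ whenever $J\xi=\xi$, and the same holds for all matrix amplifications. Its generator $H$ then satisfies
\begin{equation}\label{eq:Markov}
e^{-tH}\Delta^{1/4}x\Omega=\Delta^{1/4}\Phi_t(x)\Omega,\qquad x\in M,
\end{equation}
with unital completely positive maps $\Phi_t$ that preserve the state $\ip{\Omega,\cdot\,\Omega}$ \cite{Cip97}.

\begin{theorem}[{\cite[Lemma 5.1]{VW26}}]\label{thm:VW}
Every quantum Dirichlet form satisfies \eqref{eq:boost} for all vectors $\xi$ and all $t\in\IR$.
\end{theorem}

\subsection{Analytic functions}

Let $\Sigma=\{0<\Re z<1/2\}$ and $d\mu(t)=2\,dt/\cosh2\pi t$. If $f$ is bounded and continuous on $\overline\Sigma$ and analytic on $\Sigma$, Poisson's formula reads
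\begin{equation}\label{eq:Poisson}
f(1/4)=\int_\IR\frac{f(it)+f(1/2+it)}2\,d\mu(t).
\end{equation}
The corresponding inequality for $\log\abs f$ gives the \emph{two-constants theorem}: if $\abs f\leq2$ on $\overline\Sigma$ and $\abs{f(it)}\leq\epsilon$ for $\abs t\leq1$, then $\abs{f(1/4)}\leq C\epsilon^c$. Likewise, if a uniformly bounded sequence of such functions tends to $0$ on $i\IR$, it tends to $0$ at $1/4$. For harmonic $u\geq0$ on $\Sigma$, Harnack's inequality gives
\begin{equation}\label{eq:Harnack}
cs\,u(1/4)\leq u(s)\leq Cs^{-1}u(1/4),\qquad0<s\leq1/4.
\end{equation}

\begin{lemma}\label{lem:Markov}
Let $n\in\IN$ and let $f$ be analytic and bounded by $B$ on an open set $O$.
\begin{enumerate}[(a)]
\item If $O=\{\abs z<4\}$ and every point of $[0,1]$ is within $1/(4n^2)$ of a point of $[0,1]$ at which $\abs f\leq m$, then $\abs f+n^{-2}\abs{f'}\leq C(m+3^{-n}B)$ on $[0,1]$.
\item If $O=\{\abs{\Re z}<1/2\}$ and $\Re f\geq0$ on $\Sigma$, then
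\begin{equation*}
\Re f(0)+\abs{\Re f'(0)}\leq Cn^4\Re f(1/4)+CBe^{-n}.
\end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The Taylor polynomial $p$ of degree $n$ satisfies $\abs{f-p}+\abs{f'-p'}\leq C3^{-n}B$ on $[0,1]$. Markov's inequality $\norm{p'}_\infty\leq2n^2\norm p_\infty$ on $[0,1]$ gives $\norm p_\infty\leq m+C3^{-n}B+\frac12\norm p_\infty$, and the claim follows.

(b) Apply (a) to $\frac12\big(f(z/8)+\overline{f(\bar z/8)}\big)$. By \eqref{eq:Harnack}, this function is bounded by $Cn^2\Re f(1/4)$ on $[1/(4n^2),1]$.
\end{proof}

\section{States of low energy}\label{sec:local}

In this section we prove that states of low energy can be recovered from a half-line (Corollary \ref{cor:recovery}). The main arguments are finite-dimensional.

A \emph{profile} is a finitely supported function $a\colon\IZ\to[0,1]$. We put
\begin{align}
H[a]&=\sum_x\big(2a_x^2k^{(x)}-a_xa_{x+1}V_x\big)\notag\\
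&=\sum_xa_x^2\Big(2k^{(x)}-\frac{V_{x-1}+V_x}2\Big)+\frac12\sum_x(a_x-a_{x+1})^2V_x.\label{eq:IMS}
\end{align}
Fix a bond $(x,x+1)$ and finite intervals $L=[y,x]$ and $R=[x+1,y']$ whose union contains the support of $a$. Then $H[a]=K_L+K_R-\sum_il_ir_i$, where $l_i=a_xv_i^{(x)}$, $r_i=a_{x+1}v_i^{(x+1)}$, and $K_L$, $K_R$ act on $L$, $R$.

Let $Z$ be an arbitrary finite auxiliary system. On the Hilbert--Schmidt operators on $RZ$ define
\begin{equation*}
\sH_R\xi=K_R\xi+\xi K_R-\sum_ir_i\xi r_i,
\end{equation*}
and define $\sH_L$ in the same way. Let $a^+$ and $a^-$ be the profiles that are symmetric about the bond and agree with $a$ on its right and on its left, respectively. Up to multiplicity, $\sH_R$ and $\sH_L$ are unitarily equivalent to $H[a^+]$ and $H[a^-]$.

The next lemma is the trace inequality of Kennedy, Lieb and Shastry \cite{KLS88}, with an auxiliary system added.

\begin{lemma}\label{lem:KLS}
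Every state $\psi$ on $LRZ$ satisfies
\begin{equation*}
\ip{\psi_L^{1/2},\sH_L\psi_L^{1/2}}+\ip{\psi_{RZ}^{1/2},\sH_R\psi_{RZ}^{1/2}}\leq2\psi(H[a]).
\end{equation*}
\end{lemma}
\begin{proof}
We have to show $2\psi(l_ir_i)\leq W(\psi_L;l_i)+W(\psi_{RZ};r_i)$. By monotonicity of $W$ we may enlarge $Z$ and assume that $\psi$ is pure. Let $s_m$ be its Schmidt coefficients. In the Schmidt bases, the inequality reads
\begin{equation*}
2\sum_{m,n}s_ms_n(l_i)_{mn}(r_i)_{mn}\leq\sum_{m,n}s_ms_n\big(\abs{(l_i)_{mn}}^2+\abs{(r_i)_{mn}}^2\big),
\end{equation*}
which is clear.
\end{proof}

\begin{proposition}\label{prop:QEI}
$H[a]\geq0$ for every profile $a$.
\end{proposition}
\begin{proof}
We use the chessboard argument \cite{DLS78,FILS78}. On a ring of $2m$ sites, let $e_m$ be the lowest eigenvalue of $H[1]$ per site, and let $E(a)$ be the lowest eigenvalue of $H[a]-e_m\sum_xa_x^2$. The proof of Lemma \ref{lem:KLS}, applied to a cut through two opposite bonds, gives $E(a^-)+E(a^+)\leq2E(a)$.

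Among the minimizers of $E$ with values in a given finite set, choose one with the fewest jumps. If it has a jump, cut the ring there. Both reflected profiles are then minimizers, and one of them has fewer jumps. So the minimizer is constant, and hence $E(a)\geq0$ for all $a$.

Finally, every limit of translation-averaged ground states of the rings is $\tau$-invariant. Therefore $\liminf_me_m\geq0$.
\end{proof}

Let $\chi=1$ on $[0,1]$, $\chi(s)=\cos\frac\pi2(s-1)$ on $[1,2]$ and $\chi=0$ on $[2,\infty)$. For $r\in\IN$ put $a^r_x=\chi(\abs{x-1/2}/r)$ and $H_r=H[a^r]$. We claim that
\begin{equation}\label{eq:window}
0\leq\omega(H_r)\leq C/r,\qquad H_r\leq H_s+C/r\quad\text{for }s\geq2r.
\end{equation}
Indeed, $a^r$ gives the same total weight to even and odd sites, so the first sum in \eqref{eq:IMS} has expectation $0$ in $\omega$. The second sum has norm at most $C/r$. For the last inequality let $b=a^s\sqrt{1-(a^r)^2}$. Then $(a^s)^2=(a^r)^2+b^2$, so $\norm{H_s-H_r-H[b]}\leq C/r$ by \eqref{eq:IMS}, and $H[b]\geq0$.

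We now use irreducibility. Let $X$ be the site $x+1$ and write $\Ad(w)\xi=w\xi w^\ast$. A map is \emph{completely positive over $R$} if it is a sum of maps $\Ad(w)$ with $w\in B(R)$. Such a map acts on the operators on $RZ$ for every $Z$.

\begin{lemma}\label{lem:histories}
There are $m,r_0\in\IN$ and $t_0\in(0,1]$ with the following property. Suppose that $a=1$ within distance $r_0$ of the bond. If $w\in B(X)$ is a contraction and $0<t\leq t_0$, then there is a completely positive map $\Lambda$ over $R$ such that
\begin{equation*}
\norm{Ct^{-m}e^{-t\sH_R}\xi-\Lambda\xi-w\xi w^\ast}_2\leq C\big(t+(t\ip{\xi,\sH_R\xi})^{1/2}\big)
\end{equation*}
for every $Z$ and every operator $\xi$ on $RZ$ with $\norm\xi_2=1$.
\end{lemma}
\begin{proof}
Let $\sK\xi=K_R\xi+\xi K_R$ and $r_i(s)=e^{-sK_R}r_ie^{sK_R}$. The Dyson series reads
\begin{equation*}
e^{-t\sH_R}=\int\Ad(w_\gamma)\,d\gamma\circ e^{-t\sK},\qquad w_\gamma=r_{i_1}(s_1)\cdots r_{i_n}(s_n).
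\end{equation*}
Here $\gamma$ runs over $n\geq0$, the indices $i_l$ and the times $0<s_1<\dots<s_n<t$.

Since the interaction has finite range, $\norm{\ad_{K_R}^jr_i}\leq C^jj!$ uniformly in $a$. Fix $n$ and $j$, and let $I$ be one of $n$ equal consecutive subintervals of $[0,t]$. By scaling, there is a polynomial $p$ with $\abs p\leq Ct^{-j-1}$ on $I$ and $\int_Ip(s)s^l\,ds=(-1)^jj!\,\delta_{lj}$ for $0\leq l\leq j$. Taylor expansion gives
\begin{equation*}
\int_Ip(s)r_i(s)\,ds=\ad_{K_R}^jr_i+O(t).
\end{equation*}
By irreducibility, $B(X)$ lies in the span of finitely many products of such commutators. These do not depend on $a$ if $r_0$ is large. Using consecutive subintervals for the factors of each product, we find a function $f$ with $\int\abs{f(\gamma)}^2d\gamma\leq Ct^{-m}$ such that $w_t=\int f(\gamma)w_\gamma\,d\gamma$ satisfies $\norm{w_t-w}\leq Ct$. Now
\begin{equation*}
\norm f_2^2\int\Ad(w_\gamma)\,d\gamma-\Ad(w_t)=\frac12\iint\Ad\big(\overline{f(\gamma')}w_\gamma-\overline{f(\gamma)}w_{\gamma'}\big)\,d\gamma\,d\gamma'.
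\end{equation*}
Hence $\Lambda=Ct^{-m}e^{-t\sH_R}-\Ad(w_t)e^{-t\sK}$ is completely positive over $R$.

Finally, $\sH_R\geq0$ and $\norm{\sK-\sH_R}\leq C$. Thus $\norm{e^{-t\sK}-e^{-t\sH_R}}\leq Ct$ and $\norm{\xi-e^{-t\sH_R}\xi}_2^2\leq t\ip{\xi,\sH_R\xi}$, which proves the estimate.
\end{proof}

The proof of the next lemma uses Petz's resolvent method, in the spirit of \cite{CV20}.

\begin{lemma}\label{lem:CMI}
Let $\sigma$ be a state on $XYZ$ with $\dim X=d$, and let
\begin{equation*}
\beta=\norm{\Tr_X\sigma_{XY}^{1/2}}_2^2-\norm{\Tr_X\sigma^{1/2}}_2^2.
\end{equation*}
Then $I(X:Z|Y)\leq(2\pi d\beta)^{1/2}$.
\end{lemma}
\begin{proof}
We may assume that $\sigma$ is invertible. Let $\nu=1_X\otimes(\Tr_X\sigma^{1/2})^2$. Let $\Delta_1$ be the relative modular operator of $(\nu,\sigma)$ and $\Delta_0$ that of their marginals on $XY$. We write $\ip\cdot$ for expectations in the vectors $\sigma^{1/2}$ and $\sigma_{XY}^{1/2}$, respectively. By \eqref{eq:variational},
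\begin{equation*}
f(\lambda)=\ip{(\lambda+\Delta_1)^{-1}}-\ip{(\lambda+\Delta_0)^{-1}}\geq0.
\end{equation*}
Put $b=\norm{\Tr_X\sigma^{1/2}}_2$. Then $\ip{\Delta_1^{1/2}}=b^2$, and $\ip{\Delta_0^{1/2}}\leq b(b^2+\beta)^{1/2}$ by Cauchy--Schwarz. Therefore
\begin{equation*}
\frac1\pi\int_0^\infty\lambda^{1/2}f(\lambda)\,d\lambda=\ip{\Delta_0^{1/2}}-\ip{\Delta_1^{1/2}}\leq\frac\beta2.
\end{equation*}
By (E3) we have $\sigma^{1/2}\leq d\nu^{1/2}$, so for $\epsilon>0$,
\begin{equation*}
\int_0^\epsilon f(\lambda)\,d\lambda\leq\ip{\log(1+\epsilon\Delta_1^{-1})}\leq\epsilon^{1/2}\Tr(\sigma^{3/2}\nu^{-1/2})\leq d\epsilon^{1/2}.
\end{equation*}
On the other hand, $\int_0^\infty f=D(\sigma\Vert\nu)-D(\sigma_{XY}\Vert\nu_{XY})$. Since $\nu$ acts trivially on $X$, this is the sum of $I(X:Z|Y)$ and the loss of relative entropy between $YZ$ and $Y$, which is nonnegative. Thus $I(X:Z|Y)\leq d\epsilon^{1/2}+\frac\pi2\beta\epsilon^{-1/2}$. Now optimize over $\epsilon$.
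\end{proof}

\begin{proposition}\label{prop:lowenergy}
Suppose that $a=1$ within distance $r_0$ of the bond, and let $\psi$ be a state on $LRZ$ with $\psi(H[a])\leq E$.
\begin{enumerate}[(a)]
\item $I(X:Z\,|\,R\setminus X)\leq CE^\alpha$.
\item $\psi(w^\ast bw)\leq C(\psi(b)+E)^\alpha$ for all unitaries $w\in B(X)$ and all $b\in B(R)$ with $0\leq b\leq1$.
\end{enumerate}
\end{proposition}
\begin{proof}
The left sides are bounded, so we may assume that the right sides are small. By Lemma \ref{lem:KLS} and Proposition \ref{prop:QEI}, both $\xi_0=\psi_R^{1/2}$ and $\xi_1=\psi_{RZ}^{1/2}$ satisfy $\ip{\xi_j,\sH_R\xi_j}\leq2E$.

(a) Put $\beta(\Lambda)=\ip{\xi_0,\Lambda\xi_0}-\ip{\xi_1,\Lambda\xi_1}$. By monotonicity of $W$, we have $\beta(\Lambda)\geq0$ if $\Lambda$ is completely positive over $R$. Moreover, $\beta(e^{-t\sH_R})\leq2tE$. Lemma \ref{lem:histories} with $t=E^{1/m}$ gives $\beta(\Ad(w))\leq CE^{1/m}$ for every contraction $w\in B(X)$. The sum of $\Ad(w)$ over the matrix units of $B(X)$ is $1_X\otimes\Tr_X$, so the claim follows from Lemma \ref{lem:CMI}.

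(b) Let $\xi'=w\xi_0w^\ast$ and $\zeta=b\xi'b$. Then $\zeta\geq0$ and $\norm\zeta_2\leq1$. By Cauchy--Schwarz,
\begin{equation*}
\ip{\zeta,\xi_0}\leq\psi(b)^{1/2},\qquad\ip{\zeta,\xi'}\geq\Tr(b\xi'^2)^2=\psi(w^\ast bw)^2.
\end{equation*}
Since $\ip{\zeta,\Lambda\xi_0}\geq0$, Lemma \ref{lem:histories} gives $\ip{\zeta,\xi'}\leq Ct^{-m}(\psi(b)^{1/2}+E^{1/2})+Ct$. Now optimize over $t$.
\end{proof}

We write $\norm\cdot_{>x}$ for the norm of the restriction of a functional to $\fA_{>x}$.

\begin{corollary}\label{cor:recovery}
Let $\phi_0,\phi_1$ be states on $\fA$ with $\limsup_r\phi_j(H_r)\leq E$. If $x<y$, then
\begin{equation*}
\norm{\phi_0-\phi_1}_{>x}^2\leq C\norm{\phi_0-\phi_1}_{>y}^{1/2}+C(y-x)E^\alpha.
\end{equation*}
\end{corollary}
\begin{proof}
Let $Z$ be a qubit and let $\psi=\frac12\sum_j\phi_j\otimes e_{jj}$, restricted to the sites in $[1-2r,2r]$. By Proposition \ref{prop:lowenergy}(a) and the chain rule,
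\begin{equation*}
I(Z:[x+1,2r])\leq I(Z:[y+1,2r])+C(y-x)(E+o(1))^\alpha.
\end{equation*}
Bound the left side from below by Pinsker's inequality and the first term on the right from above by (E2). Then let $r\to\infty$.
\end{proof}

\section{The Hamiltonian as a quantum Dirichlet form}\label{sec:Dirichlet}

In this section we show that $\cH$ is the standard Hilbert space of the half-chain algebra and that $H$ generates a quantum Dirichlet form. The first statement includes Haag duality, which was established for the critical XY chain in \cite{KMSW06}. See also \cite{NPW26} for its relation to reflection positivity in topologically ordered models.

\begin{lemma}\label{lem:faithful}
For every local $A\in\fA_{>0}$ there are $C_A,\alpha_A>0$ such that $\omega(A^\ast bA)\leq C_A\omega(b)^{\alpha_A}$ for all $b\in\fA_{>0}$ with $0\leq b\leq1$.
\end{lemma}
\begin{proof}
Let $P_x$ be the normalized partial trace over site $x$. It is the average of $b\mapsto w^\ast bw$ over the unitaries $w$ at $x$. By Proposition \ref{prop:lowenergy}(b) and \eqref{eq:window}, we have $\omega(P_xb)\leq C\omega(b)^\alpha$ for $b\in\fA_{>x-1}$ with $0\leq b\leq1$. If $A$ is supported in $[1,m]$, then (E3) gives $A^\ast bA\leq d^{2m}\norm A^2P_m\cdots P_1b$. The claim follows by iteration.
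\end{proof}

By Kaplansky's density theorem, this estimate extends to the weak closure of $\fA_{>0}$ in the GNS representation.

\begin{proposition}\label{prop:standard}
The vector $\Omega$ is cyclic and separating for $M=\fA_{>0}''$. Its modular conjugation satisfies $JAJ=\Theta_0(A)$ for all $A\in\fA$. In particular, $M'=\fA_{\leq0}''$. If $\omega$ is extremal among the periodic ground states, then it is pure.
\end{proposition}
\begin{proof}
Let $(\cH_0,\Omega_0)$ be the GNS representation of $\omega|_{\fA_{>0}}$, and let $M_0$ be the von Neumann algebra it generates. By Lemma \ref{lem:faithful}, $\Omega_0$ is separating for $M_0$. Let $J_0$ be its modular conjugation. We extend the representation to $\fA$ by letting $\Theta_0(A)$ act as $J_0AJ_0$ for $A\in\fA_{>0}$. Let $\omega'$ be the state on $\fA$ given by $\Omega_0$.

Cut $a^r$ at the bond $(0,1)$. By martingale convergence, Lemma \ref{lem:KLS} and Proposition \ref{prop:QEI},
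\begin{equation*}
\omega'(H_r)=2\omega(K_R)-\sum_i\lim_{s\to\infty}W(\omega_{[1,s]};v_i^{(1)})\leq2\omega(H_r)\to0.
\end{equation*}
Since $\omega'=\omega$ on $\fA_{>0}$, Corollary \ref{cor:recovery} with $E=0$ shows that $\omega'=\omega$ on $\fA_{>x}$ for every $x$. Thus the extended representation is the GNS representation of $\omega$. This proves all claims but the last.

The same argument at the bond $(1,2)$ shows that $UJ$ is the modular conjugation of $\fA_{>1}''$. The commutant $\fA'$ is the center of both $M$ and $\fA_{>1}''$. Hence conjugation by $J$ and by $UJ$ both act on it as $y\mapsto y^\ast$, and $\fA'$ commutes with $U$. An extremal periodic ground state is $\tau$-ergodic, so in this case $\fA'=\IC1$.
\end{proof}

From now on $\Delta$ is the modular operator of $(M,\Omega)$ and $\cE(\xi)=\norm{H^{1/2}\xi}^2$. If $\cK$ is a finite-dimensional Hilbert space, we let operators on $\cH$ act on the first factor of $\cH\otimes\cK$ and extend $\cE$ accordingly. We write $\omega_\xi=\ip{\xi,\cdot\,\xi}$ for the functional on $\fA$ induced by $\xi\in\cH\otimes\cK$.

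\begin{theorem}\label{thm:Dirichlet}
For every $\xi$ we have $\cE(\xi)=\lim_r\ip{\xi,H_r\xi}$ in $[0,\infty]$. Moreover, $\cE$ is a quantum Dirichlet form with respect to $(M,\Omega)$.
\end{theorem}
\begin{proof}
The limit $\cE'(\xi)$ exists by \eqref{eq:window}. Suppose that $\cE'(\xi)<\infty$ and let $B$ be a local unitary. Then $\ip{B\xi,H_rB\xi}$ is bounded in $r$. Since $H_r\geq0$ and $\omega(H_r)\to0$, Cauchy--Schwarz gives
\begin{equation}\label{eq:weaknull}
\ip{B\xi,H_r\Omega}\to0.
\end{equation}
By linearity this holds for all local $B$.

For local $A$ and large $r$ we have $H_rA\Omega=HA\Omega+AH_r\Omega$. By \eqref{eq:weaknull} for the vector $\Omega$, it follows that $\cE'(A\Omega)=\cE(A\Omega)$. Then \eqref{eq:window} gives $\ip{\xi,H_r\xi}\leq\cE(\xi)+C\norm\xi^2/r$, first for $\xi=A\Omega$ and then, by the core property, for all $\xi$. Thus $\cE'\leq\cE$.

Conversely, if $\cE'(\xi)<\infty$, then by \eqref{eq:weaknull},
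\begin{equation*}
\abs{\ip{\xi,HA\Omega}}=\lim_r\abs{\ip{\xi,H_rA\Omega}}\leq\cE'(\xi)^{1/2}\cE(A\Omega)^{1/2}.
\end{equation*}
As the vectors $A\Omega$ form a core for $H$, this implies $\cE(\xi)\leq\cE'(\xi)$.

By Proposition \ref{prop:standard} we have $H_r=K_R+JK_RJ-\sum_iv_i^{(1)}Jv_i^{(1)}J$ with $K_R\in M$. In particular, $H_r$ commutes with $J$. If $J\xi=\xi$, then $\xi_+$ and $\xi_-$ have orthogonal supports in both $M$ and $M'$. Hence
\begin{equation*}
\ip{\xi_+,H_r\xi_-}=-\sum_i\ip{\xi_+,v_i^{(1)}Jv_i^{(1)}J\xi_-}\leq0,
\end{equation*}
and therefore $\ip{\xi_+,H_r\xi_+}\leq\ip{\xi,H_r\xi}$. The same argument applies to the matrix amplifications. Now let $r\to\infty$.
\end{proof}

\section{Comparison with the transfer operator}\label{sec:transfer}

In this section we prove the central estimate of the article, Theorem \ref{thm:comparison}. We begin with the action of the modular group on the translation.

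\begin{lemma}\label{lem:transfer}
The function $U(it)=\Delta^{it}U\Delta^{-it}$ extends to a weakly continuous contraction-valued function on $\overline\Sigma$ that is analytic on $\Sigma$ and satisfies $U(1/2+it)=U(it)^\ast$. The \emph{transfer operator} $T=U(1/4)$ is positive, $T\Delta^{1/4}x\Omega=\Delta^{1/4}\tau(x)\Omega$ for $x\in M$, and
\begin{equation}\label{eq:average}
T^j=\int_\IR\Delta^{it}\,\frac{U^j+U^{-j}}2\,\Delta^{-it}\,d\mu(t),\qquad j\geq0.
\end{equation}
\end{lemma}
\begin{proof}
Since $\tau(M)\subset M$, we have $UJ\Delta^{1/2}\subset J\Delta^{1/2}U$. Together with $JUJ=U^{-1}$ this gives $U^{-1}\Delta^{1/2}\subset\Delta^{1/2}U$. Apply the three lines theorem to $\ip{\Delta^{\bar z}\eta,U\Delta^{-z}\xi}$ for vectors $\xi,\eta$ with compact spectral support for $\log\Delta$. This yields the extension and the action of $T$. Formula \eqref{eq:average} is \eqref{eq:Poisson} for $U(z)^j$.

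For $x\in\fA_{>0}$ and $y=\tau(x)$ we have
\begin{equation*}
\ip{\Delta^{1/4}x\Omega,T\Delta^{1/4}x\Omega}=\omega(\Theta_0(x)\tau(x))=\omega(\Theta_1(y)y).
\end{equation*}
This is nonnegative by Proposition \ref{prop:standard} at the bond $(1,2)$.
\end{proof}

In the terminology of \cite{VW23,VW26}, $T$ is the $\mathcal V$-transform of $\Re U$.

Next we approximate $U(z)U^{-1}$ by matrices. For the rest of the article let
\begin{equation*}
X=\{1,2\},\qquad R=[3,r],\qquad L=[3-r,0].
\end{equation*}
All marginals of $\omega$ on finite sets are invertible by Proposition \ref{prop:standard}. For $0\leq\delta\leq1/2$ put
\begin{equation*}
\omega^\delta_{XR}=(1-\delta)\omega_{XR}+\delta d^{-2}\omega_R,\qquad g_R^\delta=\log\omega_R-\log\omega_{XR}^\delta,
\end{equation*}
and define $\omega_{LX}^\delta$ and $g_L^\delta$ in the same way. Let
\begin{equation*}
Q_r^\delta(z)=(\omega^\delta_{XR})^z\,\omega_R^{-z}\,\omega_L^{-z}\,(\omega_{LX}^\delta)^z,\qquad\Gamma_r^\delta=-(Q_r^\delta)'(0)=g_R^\delta+g_L^\delta.
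\end{equation*}

\begin{lemma}\label{lem:approx}
\begin{enumerate}[(a)]
\item $\norm{Q_r^\delta(z)}\leq1$ on $\overline\Sigma$, and $\norm{g_R^\delta}\leq\log(d^2/\delta)$ for $\delta>0$. Every state $\phi$ satisfies $0\leq S(X|R)_\phi+S(X|L)_\phi\leq\phi(\Gamma_r^\delta)$.
\item $\omega\big((g_R^\delta-g_R^0)^2\big)\leq2\delta$ and $\omega\big(\abs{(\omega_{XR}^\delta)^{it}-\omega_{XR}^{it}}^2\big)\leq2t^2\delta$.
\item $Q_r^0(1/4)\to TU^{-1}$ weakly as $r\to\infty$.
\end{enumerate}
The estimates for $R$ also hold for $L$.
\end{lemma}
\begin{proof}
(a) The marginal of $\omega^\delta_{XR}$ on $R$ is $\omega_R$. Thus the first claim follows from (E4) and the L\"owner--Heinz inequality. The second follows from $\delta d^{-2}\omega_R\leq\omega^\delta_{XR}\leq d^2\omega_R$. The third follows from (E1) and
\begin{equation}\label{eq:drift}
\phi(g_R^\delta)-S(X|R)_\phi=D(\phi_{XR}\Vert\omega_{XR}^\delta)-D(\phi_R\Vert\omega_R)\geq0.
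\end{equation}

(b) Expand in the eigenbases of $\omega_{XR}$ and $\omega_{XR}^\delta$, and use $\log^2s\leq s+s^{-1}-2$ and $\abs{s^{it}-1}\leq\abs{t\log s}$. This bounds the two quantities by $\epsilon$ and $t^2\epsilon$, where
\begin{equation*}
\epsilon=\Tr\big(\omega_{XR}^2(\omega_{XR}^\delta)^{-1}\big)-1\leq\frac\delta{1-\delta}.
\end{equation*}

(c) Let $N=UMU^\ast$, whose modular operator is $\Delta_N=U\Delta U^\ast$. We have $M=B(X)\otimes N$ and $N'=B(X)\otimes M'$. The spatial derivative of $\Tr_X\otimes\,\omega|_N$ with respect to $\omega|_{M'}$ equals that of $\omega|_N$ with respect to $\Tr_X\otimes\,\omega|_{M'}$; call it $\Delta_\ast$. By \cite[Section IX.3]{Tak03}, $\Delta^{it}=c_t\Delta_\ast^{it}$ and $\Delta_N^{-it}=c_t'\Delta_\ast^{-it}$, where
\begin{equation*}
c_t=(D\omega|_M:D(\Tr_X\otimes\,\omega|_N))_t,\qquad c'_t=(D\omega|_{N'}:D(\Tr_X\otimes\,\omega|_{M'}))_t.
\end{equation*}
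Hence $U(it)U^{-1}=\Delta^{it}\Delta_N^{-it}=c_t(c'_{-t})^\ast$. By martingale convergence of the cocycles, this is the strong limit of $Q_r^0(it)$. Since all functions involved are contractive on $\overline\Sigma$, weak convergence at $1/4$ follows.
\end{proof}

The following lemma expresses that momenta of order one cost energy.

\begin{lemma}\label{lem:momentum}
There are $C,\kappa$ with the following property. Let $n\in\IN$ and let $\eta\in\cH\otimes\cK$ be a unit vector such that $\omega_\eta\leq4^n\omega$ on $\fA_{>2n}$ and on $\fA_{\leq0}$. If $\cE(\eta)\leq(Cn^\kappa)^{-1}$, then $\norm{(1-U)\eta}^2<1/2$.
\end{lemma}
\begin{proof}
Suppose that $\cE(\eta)\leq E$, where $0<E\leq1$. Write $\phi=\omega_\eta$, and let $\rho_j$ be the normal state $\phi\circ\tau^j$ on $M$. Then $\rho_j\leq4^n\omega$ for $j\geq n$. Fix $\gamma\in(0,1/2)$, to be chosen at the end, and put $\delta=4^{-n}\gamma$. Constants that depend on $\gamma$ are denoted by $C_\gamma$.

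\emph{Step 1: $\rho_0$ is almost translation invariant.} We have $\rho_n=\ip{y'\Omega,\cdot\,\Omega}$ with $y'\in M'$ and $0\leq y'\leq4^n$. For a contraction $b\in M$, the function
\begin{equation*}
f(z)=\ip{\Delta^{-1/4}y'\Omega,T^z\Delta^{1/4}b\Omega}
\end{equation*}
is analytic and bounded by $4^n$ on $\{\Re z>0\}$. At the positive integers, $f(j)=\rho_{n+j}(b)$ has modulus at most $1$. Let $p\geq64n^2$ be an integer. Lemma \ref{lem:Markov}(a), applied to $f(p+pz/4)$ with $2n$ in place of $n$, gives $\abs{f(p+1)-f(p)}\leq Cn^2/p$. Hence
\begin{equation*}
\norm{\phi-\phi\circ\tau}_{>2(n+p)}\leq Cn^2/p.
\end{equation*}
By Theorem \ref{thm:Dirichlet}, Corollary \ref{cor:recovery} applies to $\phi$ and $\phi\circ\tau$. It yields $\norm{\rho_0-\rho_1}^2\leq Cnp^{-1/2}+CpE^\alpha$. With $p=\lceil64n^2E^{-\alpha/2}\rceil$ we obtain
\begin{equation*}
\norm{\rho_0-\rho_j}\leq j\norm{\rho_0-\rho_1}\leq CjnE^{\alpha/8}.
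\end{equation*}

\emph{Step 2: $\phi(\Gamma_r^\delta)$ is small.} The numbers $D_j=D(\rho_j\Vert\omega|_M)$ decrease in $j$ and lie in $[0,2n]$ for $j\geq n$. So there is $j\in[n,n+2n/\gamma]$ with $D_j-D_{j+1}\leq\gamma$. Put $\rho=\rho_j$. If $E\leq(C_\gamma n^\kappa)^{-1}$, Step 1 gives
\begin{equation}\label{eq:close}
\norm{\rho_0-\rho}\leq\frac{\gamma^2}{\log(d^2/\delta)},\qquad\rho\leq4^n\omega.
\end{equation}
We use Lemma \ref{lem:approx}(a) and (E2) to replace $\phi$ by $\rho$. Then \eqref{eq:drift} and $\omega^\delta_{XR}\geq(1-\delta)\omega_{XR}$ give
\begin{equation*}
\phi(g_R^\delta)-S(X|R)_\phi\leq D(\rho_{XR}\Vert\omega_{XR})-D(\rho_R\Vert\omega_R)+2\delta+C\gamma.
\end{equation*}
The difference of relative entropies tends to $D_j-D_{j+1}$. Hence the left side is at most $C\gamma$ for large $r$.

The reflection $\Theta_1$ exchanges $L$ and $R$ and preserves $\omega$ and $\cE$. Thus the same estimate and the analog of \eqref{eq:close} hold on the left.

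Let $Z$ purify $\phi_{LXR}$. By (E1), the chain rule and Proposition \ref{prop:lowenergy}(a) for the profile $a^{\lfloor r/4\rfloor}$,
\begin{equation*}
S(X|R)_\phi+S(X|L)_\phi=I(X:Z|R)\leq C(E+o(1))^\alpha.
\end{equation*}
After increasing $C_\gamma$, we conclude that $\phi(\Gamma_r^\delta)\leq C\gamma$ for large $r$.

\emph{Step 3: conclusion.} The function $u(z)=1-\Re\phi(Q_r^\delta(z))$ is harmonic and nonnegative on $\Sigma$. It vanishes at $0$, and its derivative there along the real axis is $\phi(\Gamma_r^\delta)$. By \eqref{eq:Harnack}, $u(1/4)\leq C\gamma$ for large $r$.

For $\abs t\leq1$, Lemma \ref{lem:approx}(b) and \eqref{eq:close} give
\begin{equation*}
\norm{((\omega_{XR}^\delta)^{it}-\omega_{XR}^{it})\eta}^2\leq2\cdot4^n\delta+4\norm{\rho_0-\rho}\leq C\gamma,
\end{equation*}
and similarly on the left. Therefore $\abs{\phi(Q_r^\delta(it))-\phi(Q_r^0(it))}\leq C\gamma^{1/2}$ for $\abs t\leq1$. The two-constants theorem and Lemma \ref{lem:approx}(c) now yield
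\begin{equation*}
\Re\ip{T\eta,U^{-1}\eta}\geq1-\epsilon,\qquad\epsilon=C\gamma^c.
\end{equation*}
It follows that $\norm{T\eta-U^{-1}\eta}^2\leq2\epsilon$. Since $0\leq T\leq1$, we also have $\norm{\eta-T\eta}^2\leq1-\norm{T\eta}^2\leq2\epsilon$. Thus $\norm{(1-U)\eta}^2\leq8\epsilon$, which is less than $1/2$ if $\gamma$ is small enough.
\end{proof}

We call $\xi\in\cH\otimes\cK$ \emph{subordinate} if $\omega_\xi\leq\omega$ on $M$ and on $M'$. For $\cK=\IC$ this means that $\xi=x\Omega=x'\Omega$ with contractions $x\in M$ and $x'\in M'$. The set of subordinate vectors is invariant under $\Delta^{it}$.

\begin{theorem}\label{thm:comparison}
If $\xi\in\cH\otimes\cK$ is subordinate and $n\in\IN$, then
\begin{equation*}
\ip{\xi,(1-T)\xi}\leq Cn^\kappa\cE(\xi)+Ce^{-n}.
\end{equation*}
The constants do not depend on $\cK$.
\end{theorem}
\begin{proof}
Let $P=2^{-n}(1-U)^n$ and $\eta=P\xi$. Up to signs, $\eta$ is a convex combination of the vectors $U^j\xi$ with $0\leq j\leq n$. Hence $\omega_\eta\leq\omega$ on $\fA_{>2n}$ and on $\fA_{\leq0}$. Moreover, $\cE(\eta)\leq\cE(\xi)$, because $U$ commutes with $H$.

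The spectral component of $\eta$ on which $\abs{1-U}\leq1$ has squared norm at most $4^{-n}$. So if $\norm\eta^2\geq2\cdot4^{-n}$, then $\norm{(1-U)\eta}^2\geq\norm\eta^2/2$, and Lemma \ref{lem:momentum} applied to $\eta/\norm\eta$ gives $\norm\eta^2\leq Cn^\kappa\cE(\eta)$. In either case,
\begin{equation}\label{eq:filter}
\norm{P\xi}^2\leq Cn^\kappa\cE(\xi)+2\cdot4^{-n}.
\end{equation}

Write $P^\ast P=\sum_jq_jU^j$. Then $q_{-j}=q_j$ and $q_0=4^{-n}\binom{2n}n\geq\frac1{2n+1}$. For $0\leq s<1$, the sum $\sum_jq_js^{\abs j}$ is the Poisson integral of a nonnegative function on the unit circle with mean $q_0$. The Poisson kernel is at least $(1-s)/2$, so the sum is at least $q_0(1-s)/2$. By \eqref{eq:average},
\begin{equation*}
\ip{\xi,(1-T)\xi}\leq2(2n+1)\int_\IR\norm{P\Delta^{it}\xi}^2\,d\mu(t).
\end{equation*}
For $\abs t>n$ we bound the integrand by $1$. For $\abs t\leq n$ we apply \eqref{eq:filter} to $\Delta^{it}\xi$ and use Theorems \ref{thm:Dirichlet} and \ref{thm:VW}. Since $\int_{-n}^ne^{2\pi\abs t}d\mu(t)\leq8n$, the right side is at most
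\begin{equation*}
Cn^{\kappa+2}\cE(\xi)+Cn(4^{-n}+e^{-2\pi n}).\qedhere
\end{equation*}
\end{proof}

\begin{remark}
The exact constant in \eqref{eq:boost} is essential here. Any growth rate larger than $2\pi$ would replace the factor $n^\kappa$ by an exponential in $n$.
\end{remark}

\section{The dynamical exponent}\label{sec:z}

In this section we apply Theorem \ref{thm:comparison} to correlation functions. Throughout, $A$ is a self-adjoint observable supported in $[1,2m]$. The constants $C$ and $c$, but not $\kappa$, may depend on $A$ and $\omega$.

Let $\check A=\Theta_m(A)$, which is again supported in $[1,2m]$, and put
\begin{equation*}
G_A(t)=\ip{A\Omega,e^{-tH}A\Omega},\qquad F_A(j)=\omega(\Theta_0(A)\tau^j(A))+\omega(\Theta_0(\check A)\tau^j(\check A)).
\end{equation*}
The two terms of $F_A$ are the correlations of $A$ with its mirror images to the left and to the right. For example, if $A=b^{(1)}$ and $m=1$, then
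\begin{equation*}
F_A(j)=\omega(b^{(0)}b^{(2j+1)})+\omega(b^{(-1)}b^{(2j+2)}).
\end{equation*}
Since $\omega(\Theta_0(A)\tau^j(A))=\norm{T^{j/2}\Delta^{1/4}A\Omega}^2$, both $F_A$ and $G_A$ are nonnegative and decreasing.

\begin{lemma}\label{lem:local}
For every $n\in\IN$ there is $y\in M$ such that $\norm y\leq e^{Cn}$, $\norm{\Delta^{1/4}y\Omega}\leq\norm{A\Omega}$ and $\norm{A\Omega-\Delta^{1/4}y\Omega}\leq e^{-n}$.
\end{lemma}
\begin{proof}
Let $0<\lambda<1$ and $\phi=\omega_{A\Omega}|_M$. Let $\phi'$ be the positive part of $\phi-\lambda^{-1/2}\omega$ and $e$ its support. Then $\omega(e)\leq\lambda^{1/2}\phi(e)\leq C\lambda^{1/2}$. Hence $\norm{\phi'}\leq\phi(e)\leq C\lambda^c$ by Lemma \ref{lem:faithful}.

As $\phi\leq\lambda^{-1/2}\omega+\phi'$, the map $(\lambda^{-1/4}b\Omega,b\xi_{\phi'})\mapsto bA\Omega$, $b\in M$, is a contraction that intertwines the actions of $M$. Therefore $A\Omega=\lambda^{-1/4}x'\Omega+\zeta$ with a contraction $x'\in M'$ and $\norm\zeta^2\leq\norm{\phi'}$. Since $\norm{\Delta^{-1/2}x'\Omega}\leq1$, we obtain
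\begin{equation*}
\norm{\lambda(\lambda+\Delta)^{-1}A\Omega}\leq\lambda^{1/4}+\norm\zeta\leq C\lambda^c.
\end{equation*}
There is $f\in L^1(\IR)$ with $s^{3/4}/(1+s)=\int f(t)s^{it}dt$ for $s>0$. The element
\begin{equation*}
y=\lambda^{-1/4}\int_\IR f(t)\lambda^{-it}\Delta^{it}A\Delta^{-it}\,dt
\end{equation*}
of $M$ satisfies $\Delta^{1/4}y\Omega=\Delta(\lambda+\Delta)^{-1}A\Omega$. Now take $\lambda=e^{-Cn}$.
\end{proof}

The next proposition says that the spectral weight of $A\Omega$ at energies of order $1/t$ is concentrated at momenta of order $1/t$, up to logarithms. Momenta are taken modulo $\pi$, since $U$ translates by two sites.

\begin{proposition}\label{prop:cone}
Let $j,n\in\IN$ with $j\leq e^n$, and let $t\geq n^\kappa j$. Then $\eta=e^{-tH}A\Omega$ satisfies
\begin{equation*}
\norm{(1-U^j)\eta}^2\leq Cn^\kappa\frac jt\norm\eta^2+Ce^{-n}.
\end{equation*}
\end{proposition}
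\begin{proof}
First let $\xi\in\cH$ be subordinate, so that $\norm{\Delta^z\xi}\leq1$ for $\abs{\Re z}\leq1/2$. The function $f(z)=\norm\xi^2-\ip{\Delta^{\bar z}\xi,U^j\Delta^{-z}\xi}$ equals $\ip{\xi,(1-U(z)^j)\xi}$ on $\Sigma$, and $f(1/4)\leq j\ip{\xi,(1-T)\xi}$. Lemma \ref{lem:Markov}(b) and Theorem \ref{thm:comparison} give
\begin{equation}\label{eq:pointwise}
\norm{(1-U^j)\xi}^2\leq Cj\big(p^\kappa\cE(\xi)+e^{-p}\big)\qquad\text{for all }p\in\IN.
\end{equation}

Now take $y$ from Lemma \ref{lem:local} and put $\zeta=e^{-tH}\Delta^{1/4}y\Omega$. Then $\norm{\zeta-\eta}\leq e^{-n}$. Since $Ee^{-2tE}\leq(ne^{-2tE}+e^{-n})/t$ for all $E\geq0$,
\begin{equation*}
\cE(\zeta)\leq\frac1t\big(n\norm\zeta^2+Ce^{-n}\big).
\end{equation*}
By \eqref{eq:Markov} we have $\zeta=\Delta^{1/4}x\Omega=\Delta^{-1/4}Jx^\ast J\Omega$, where $x=\Phi_t(y)$ has norm at most $e^{Cn}$.

For $l\geq1$ let
\begin{equation*}
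\xi=\int_\IR g(s)\Delta^{is}\zeta\,ds,\qquad g(s)=e^{-s^2}\frac{\sin ls}{\pi s}.
\end{equation*}
The Fourier transform $\hat g$ is the convolution of $1_{[-l,l]}$ with a Gaussian probability density. Hence $\abs{1-\hat g(w)}\leq Ce^{(\abs w-l)/4}$. As $\norm{\Delta^{\pm1/4}\zeta}\leq e^{Cn}$, the choice $l=Cn$ gives $\norm{\xi-\zeta}\leq e^{-n}$.

Shifting the contour of integration by $\pm i/4$ shows that $\xi\in M\Omega\cap M'\Omega$, with implementing operators of norm at most $Ce^{l/4}\norm x$. Thus $e^{-C_1n}\xi$ is subordinate for some constant $C_1\in\IN$. Moreover, Theorem \ref{thm:VW} gives
\begin{equation*}
\cE(\xi)^{1/2}\leq\cE(\zeta)^{1/2}\int_\IR\abs{g(s)}e^{\pi\abs s}\,ds\leq Cn\,\cE(\zeta)^{1/2}.
\end{equation*}
Applying \eqref{eq:pointwise} to $e^{-C_1n}\xi$ with $p=(2C_1+2)n$, we get
\begin{equation*}
\norm{(1-U^j)\xi}^2\leq Cn^\kappa\frac jt\big(\norm\zeta^2+e^{-n}\big)+Cje^{-2n}.
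\end{equation*}
Since $\xi$ and $\zeta$ are within $2e^{-n}$ of $\eta$, the claim follows.
\end{proof}

\begin{theorem}\label{thm:z}
For all $j,n\in\IN$ with $n\geq1+\log j$,
\begin{equation*}
G_A(Cn^\kappa j)\leq F_A(j)+Ce^{-n},\qquad F_A(j)\leq C\,G_A\Big(\frac j{Cn}\Big)+Ce^{-n}.
\end{equation*}
\end{theorem}
\begin{proof}
For $x,y\in M$, formula \eqref{eq:Markov} and the Kadison--Schwarz inequality give
\begin{equation*}
\abs{\ip{\Delta^{1/4}y\Omega,e^{-tH}x\Omega}}=\abs{\ip{\Phi_t(y)\Omega,\Delta^{1/4}x\Omega}}\leq\norm{y\Omega}\norm{\Delta^{1/4}x\Omega}.
\end{equation*}
Since $M\Omega$ is a core for $\Delta^{1/4}$, it follows that
\begin{equation}\label{eq:KS}
\abs{\ip{Jy\Omega,e^{-tH}x\Omega}}\leq\norm{\Delta^{1/4}y\Omega}\norm{\Delta^{1/4}x\Omega}.
\end{equation}
Let $l=\lceil j/2\rceil$, $t=Cn^\kappa j$ and $\eta=e^{-tH}A\Omega$. We apply Proposition \ref{prop:cone} to the power $U^{m+2l}$, with $n$ increased by a constant. For $C$ large, this gives
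\begin{equation*}
G_A(2t)=\norm\eta^2\leq2\Re\ip{\eta,U^{m+2l}\eta}+Ce^{-n}.
\end{equation*}
Since $\tau^{-m-l}(A)=\Theta_0(\tau^l(\check A))$, we have
\begin{equation*}
\ip{\eta,U^{m+2l}\eta}=\ip{J\tau^l(\check A)\Omega,e^{-2tH}\tau^l(A)\Omega}.
\end{equation*}
By \eqref{eq:KS}, twice its modulus is at most $F_A(2l)\leq F_A(j)$. This proves the first inequality.

The second inequality follows by the argument of \cite{HK06,NS06}, which we recall. We may assume $n\leq cj/2$, since otherwise the claim follows from $F_A(j)\leq2\norm{A\Omega}^2\leq CG_A(1)$. Let $\nu$ be the spectral measure of $H$ between $\Theta_0(A)\Omega$ and $\tau^j(A)\Omega$. By the Lieb--Robinson bound,
\begin{equation*}
f(s)=\int e^{isE}d\nu(E)-\int e^{-isE}d\bar\nu(E)=\omega\big([\Theta_0(A),e^{isH}\tau^j(A)e^{-isH}]\big)
\end{equation*}
satisfies $\abs{f(s)}\leq C\abs se^{-cj}$ for $\abs s\leq cj$.

Let $\theta$ be the Gaussian distribution function with mean $E_0=2n/(cj)$ and variance $w^2=2n/(cj)^2$. Then
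\begin{equation*}
\int\theta(E)\,d\nu-\int\theta(-E)\,d\bar\nu=\frac1{2\pi i}\int_\IR f(s)e^{-isE_0-w^2s^2/2}\frac{ds}s=O(e^{-n}).
\end{equation*}
We have $\theta\leq e^{-n}$ on $(-\infty,0]$ and $1-\theta\leq e^{-n}$ on $[2E_0,\infty)$. Since $J$ and $U$ commute with $H$, it follows that
\begin{equation*}
\omega(\Theta_0(A)\tau^j(A))\leq\abs\nu([0,2E_0])+Ce^{-n}\leq e\,G_A\Big(\frac1{2E_0}\Big)+Ce^{-n}.
\end{equation*}
The same holds for $\check A$, and $G_{\check A}=G_A$.
\end{proof}

Taking $n$ of order $\log^2j$ and $n=j$, respectively, gives the following consequences.

\begin{corollary}\label{cor:z}
In $[0,\infty]$ we have
\begin{equation*}
\liminf_{t\to\infty}\frac{-\log G_A(t)}{\log t}=\liminf_{j\to\infty}\frac{-\log F_A(j)}{\log j},
\end{equation*}
and the same holds with $\limsup$. In particular, $F_A(j)=j^{-\beta+o(1)}$ if and only if $G_A(t)=t^{-\beta+o(1)}$. If $F_A$ decays exponentially, then $G_A(t)\leq C\exp(-t^c)$.
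\end{corollary}

The dynamical exponent is defined by the relation $G_A(t)=t^{-\beta/z+o(1)}$ for observables with $F_A(j)=j^{-\beta+o(1)}$ and $0<\beta<\infty$. Thus $z=1$ whenever it is defined.

\section{Entanglement entropy}\label{sec:entropy}

In this final section we bound the entropy of intervals. Here it matters that Theorem \ref{thm:comparison} is uniform in the auxiliary space. We first use it to improve the power $E^\alpha$ in Proposition \ref{prop:lowenergy}(a) to an almost linear bound.

\begin{proposition}\label{prop:linear}
Let $\xi\in\cH\otimes\cK$ be a unit vector with $\omega_\xi=\omega$ on $M$ and on $M'$. Then for every $n\in\IN$,
\begin{equation*}
\limsup_{r\to\infty}\big(S(X|R)_{\omega_\xi}+S(X|L)_{\omega_\xi}\big)\leq Cn^\kappa\cE(\xi)+Ce^{-n}.
\end{equation*}
\end{proposition}
\begin{proof}
The vector $\xi$ induces $\omega$ on $XR$, and $U\xi$ induces $\omega$ on $LX$. For $s=\Re z$ we therefore have
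\begin{equation*}
\norm{\omega_R^{-z}\omega_{XR}^z\xi}^2=\Tr\big(\omega_{XR}^{1+2s}\omega_R^{-2s}\big).
\end{equation*}
This function is convex in $s$. It equals $d^2$ at $s=-1/2$ and is at most $d^2$ at $s=1/2$ by (E3). The same holds for $\norm{\omega_L^{-z}\omega_{LX}^zU\xi}^2$.

Hence $f_r(z)=1-\ip{\xi,Q_r^0(z)U\xi}$ is bounded by $1+d^2$ for $\abs{\Re z}\leq1/2$. By Lemma \ref{lem:approx}, its real part is nonnegative on $\Sigma$, and $f_r(1/4)\to\ip{\xi,(1-T)\xi}$. Lemma \ref{lem:Markov}(b) and Theorem \ref{thm:comparison} give
\begin{equation}\label{eq:mixed}
\frac12\norm{(1-U)\xi}^2+\limsup_{r\to\infty}\abs{\Re\ip{\xi,\Gamma_r^0U\xi}}\leq Cn^\kappa\cE(\xi)+Cn^4e^{-n}.
\end{equation}
Let $\delta=e^{-2n}$. Then $0\leq\Gamma_r^\delta\leq Cn$, and by Lemma \ref{lem:approx}(b),
\begin{align*}
\ip{\xi,\Gamma_r^\delta\xi}&\leq\ip{\xi,\Gamma_r^\delta\xi}+\ip{U\xi,\Gamma_r^\delta U\xi}\\
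&=2\Re\ip{\xi,\Gamma_r^\delta U\xi}+\ip{(1-U)\xi,\Gamma_r^\delta(1-U)\xi}\\
&\leq2\Re\ip{\xi,\Gamma_r^0U\xi}+4(2\delta)^{1/2}+Cn\norm{(1-U)\xi}^2.
\end{align*}
Combine this with \eqref{eq:mixed} and Lemma \ref{lem:approx}(a), and replace $n$ by $2n$ to absorb the polynomial factor in front of $e^{-n}$.
\end{proof}

\begin{theorem}\label{thm:entropy}
Let $\omega$ be a pure periodic ground state of an irreducible reflection positive chain. Then every interval $B$ of length $\ell\geq2$ satisfies
\begin{equation*}
S(\omega_B)\leq C(\log\ell)^\kappa,
\end{equation*}
where $C$ and $\kappa$ depend only on the interaction. In particular, this holds for every extremal periodic ground state.
\end{theorem}
\begin{proof}
Let $\ell$ be even, $B=[1-\ell,0]$ and $Z=[-s,-\ell]$ with $s>\ell$. Let $\cK$ be the space of Hilbert--Schmidt operators on $Z$, so that $\cH\otimes\cK$ is the standard Hilbert space of $M\otimes B(Z)$. Let $\xi$ be the vector in its positive cone that represents the restriction of $\omega$ to this algebra. Note that $Z$ now acts on $\cK$, and the left half of the chain acts on $\cH$ as $M'$.

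We have $\omega_\xi=\omega$ on $M$. As $\xi$ is fixed by the modular conjugation, the same is true on $M'$. Therefore, Theorem \ref{thm:Dirichlet}, \eqref{eq:window} and martingale convergence give
\begin{equation*}
\cE(\xi)=\omega(V_0)-\ip{\xi,V_0\xi}=\omega(V_0)-\lim_{r\to\infty}\sum_iW(\omega_{[1,r]\cup Z};v_i^{(1)}).
\end{equation*}

The profile $a^{\ell/2}$ is supported in $[1-\ell,\ell]$, so $Z$ is an auxiliary system for it. Cut it at the bond $(0,1)$ and let $K_+$ be the part of $H_{\ell/2}$ to the right of the bond. For $r\geq\ell$, Lemma \ref{lem:KLS} and Proposition \ref{prop:QEI} yield
\begin{equation*}
2\omega(K_+)-\sum_iW(\omega_{[1,r]\cup Z};v_i^{(1)})\leq2\omega(H_{\ell/2}).
\end{equation*}
By reflection symmetry, $2\omega(K_+)-\omega(V_0)=\omega(H_{\ell/2})$. Hence $\cE(\xi)\leq\omega(H_{\ell/2})\leq C/\ell$, uniformly in $s$.

The state of $\xi$ on $XRZ$ is $\omega_{XRZ}$. By (E1) and Proposition \ref{prop:linear} with $n=\lceil\log\ell\rceil$,
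\begin{equation}\label{eq:CMIfinal}
\limsup_{r\to\infty}\big(S(X|R)_\omega-S(X|RZ)_\omega\big)\leq C\frac{(\log\ell)^\kappa}\ell.
\end{equation}

All entropies below refer to $\omega$. By periodicity, $S(X|R)=S([1,r])-S([1,r-2])$. This sequence decreases by strong subadditivity, and its partial sums are bounded below, so it is nonnegative. Moreover,
\begin{equation*}
-S(X|RZ)=S(B|XRZ)-S(BX|RZ)\geq-S(B)-S(BX|RZ).
\end{equation*}
As $r,s\to\infty$, the mutual information of $BX$ and $RZ$ increases to that of $BX$ and its complement. Since $\omega$ is pure, the latter is $2S(BX)$. In other words, $S(BX|RZ)\to-S(BX)$. Thus \eqref{eq:CMIfinal} implies
\begin{equation*}
S([1-\ell,2])-S([1-\ell,0])\leq C\frac{(\log\ell)^\kappa}\ell.
\end{equation*}
Summing over even $\ell$ and using periodicity proves the bound for the intervals $[1-\ell,0]$, with $\kappa$ increased by $1$. Every interval differs from an even translate of one of these by at most two sites. The last claim follows from Proposition \ref{prop:standard}.
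\end{proof}

\end{document}
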